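\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\KL}{KL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The update time of linear sketches for graph connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The linear sketch of Ahn, Guha and McGregor recovers a spanning forest of an $n$-vertex graph from a stream of edge insertions and deletions. Its $O(\log^3 n)$ bits per vertex are optimal. Its fastest known version takes $O(\log n)$ time per update, and no super-constant lower bound was known.

We show that the optimal update time of a linear connectivity sketch of size $n\polylog n$ is $\Theta(\sqrt{\log n/\log\log n})$. The lower bound holds even for deciding connectivity with probability $2/3$. The upper bound returns a spanning forest with high probability and, when update time is measured in expectation, uses optimal space. More generally, with $B\ge\log^2 n$ words per vertex, the optimal number of words touched by an update is $\Theta(\sqrt{\log n/\log B})$. We also give a space-optimal non-linear algorithm with amortized expected update time $O((\log\log n)^3)$.
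\end{abstract}

\section{Introduction}
In the dynamic graph streaming model, a simple graph on $n$ vertices starts out empty and receives a sequence of edge insertions and deletions. The sequence is fixed independently of the algorithm's coins. At its end we must answer a query, for example whether the graph is connected, using far less memory than the graph itself occupies. Ahn, Guha and McGregor \cite{AGM12} showed that a spanning forest can be recovered from a \emph{linear sketch}: a vector $\Pi x$, where $x$ is the indicator vector of the edge set and $\Pi$ is a random matrix with $n\polylog n$ rows. Their sketch is the basic subroutine of the area. Linearity is a large part of its appeal, since sketches of different parts of a stream can be computed separately and added.

The space needed for spanning forests is well understood. Nelson and Yu \cite{NY19} proved that $\Theta(n\log^3n)$ bits is the right bound, and Chao, Cen, Ma and Wang \cite{CCMW26} determined the optimal space for every failure probability.

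Update time is not, although it is what limits implementations. The GraphZeppelin system \cite{GZ22} spends $O(\log^2n)$ time per update, which comes to roughly 500 hash evaluations on a graph with a million vertices \cite{Land25}. Tench et al.\ \cite{Land25} improved this to $O(\log n)$, which to our knowledge is still the best bound; see also \cite{DGBDT26}. There is a clear reason for the logarithm. The query runs $\Theta(\log n)$ rounds of Bor\r{u}vka's algorithm, each round needs a sketch with fresh randomness, and every edge is added to all of these sketches.

\begin{question}\label{q}
How many memory words must a linear connectivity sketch of near-linear size touch when an edge is updated?
\end{question}

The natural tool for a lower bound is due to Larsen, Nelson and Nguy\~{\^{e}}n \cite{LNN15}. They used cell sampling to bound the update time of non-adaptive algorithms for heavy hitters, point query, and norm and entropy estimation. Their randomized bounds grow with $\log(1/\delta)$, where $\delta$ is the failure probability, and are trivial for constant $\delta$. They do not treat graph problems, and we know of no earlier result that excludes the answer $O(1)$ to Question~\ref{q}.

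\paragraph{Our Results.}
We answer Question~\ref{q} up to a constant factor. Memory consists of cells of $w=\Theta(\log n)$ bits. Following Brody and Larsen \cite{BL15}, call an algorithm \emph{memoryless} if, once its initial coins are fixed:
\begin{itemize}
\item An update to an edge $e$ probes a fixed set $F(e)$ of cells. (This alone is the non-adaptivity of \cite{LNN15}.)
\item The new content of a probed cell depends only on its old content and on the update.
\end{itemize}
Linear sketches are memoryless. The \emph{update time} is $t_u=\max_e\E|F(e)|$. For the lower bound, coins are free and the query may read all memory and compute without limit. Logarithms are base two and $n$ is sufficiently large. We prove the following.
\begin{itemize}
\item Every memoryless algorithm that uses $nB$ cells, $B\ge\log n$, and decides connectivity with probability $2/3$ has (Theorem~\ref{thm:lb})
\[ t_u=\Omega\left(\sqrt{\frac{\log n}{\log B}}\right). \]
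\item For $\log^2n\le B\le n$ there is a linear sketch with $O(nB)$ cells and $t_u=O(\sqrt{\log n/\log B})$ that returns a spanning forest with probability $1-n^{-c}$, for any constant $c$. On a word RAM, with its hash functions counted in the space, an update takes expected time $O(\sqrt{\log n/\log B}+\log\log n)$ (Theorem~\ref{thm:ub}).
\end{itemize}
Taking $B=\log^2n$ gives a spanning forest sketch that is optimal in space and in update time simultaneously.

\begin{remark}
The upper bound above is in expectation. If $B\ge\log^6n$ and coins are free, the same number of probes is achievable in the worst case (Theorem~\ref{thm:wc}). In that range, $\Theta(\sqrt{\log n/\log B})$ is therefore also the optimal column sparsity of $\Pi$.
\end{remark}

\begin{remark}
The lower bound needs some restriction on the algorithm. Buffering updates gives a non-linear algorithm with optimal space and amortized expected update time $O((\log\log n)^3)$ (Theorem~\ref{thm:buf}). Thus linearity costs nothing in space for spanning forests, but provably costs time. We do not know whether the lower bound extends to non-adaptive algorithms that copy data between cells.
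\end{remark}

\paragraph{Technique.}
The lower bound starts from the idea of \cite{LNN15}, which applies cell sampling \cite{Sie04,PTW10} to updates. Many updates probe only cells from one small set, so everything the algorithm remembers about them fits in a short message. After a random relabeling, $O(t_u)$ given updates fall in such a set with small but non-negligible probability. In \cite{LNN15} this event contradicts a small $\delta$. In our setting it has probability $B^{-O(t_u^2)}$ at each vertex. We give it $n^{\Omega(1)}$ chances to occur, and make connectivity depend on a parity to which every chance contributes. This is why $t_u^2\log B$ must be $\Omega(\log n)$ even for constant $\delta$.

The difficulty is that an arbitrary sketch does not assign cells to vertices, and shared cells could serve the few unlucky vertices. We keep the shared cells occupied with a dense random graph. We then show that, on a small random subgraph, the compressed memory behaves almost like independent messages of $O(t_uw)$ bits, one per vertex. This step uses the pinning argument of Montanari \cite{Mon08} and Raghavendra and Tan \cite{RT12}. Our instance borrows the deletion of most of a star from \cite{NY19}, the question of which side a star lies on from Yu \cite{Yu21}, and the standard encoding of a parity by two strands (e.g.\ \cite{VY11}).

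The algorithm rests on the observation that small cuts need no fresh randomness. A sketch that recovers a cut \emph{entirely} has an output that does not depend on its coins, so one such sketch serves all rounds. The fresh sketches then handle only cuts with $\Omega(\log n)$ edges, and each needs to hold only a $\Theta(1/\log n)$ fraction of the edges. Sparse recovery has been combined with graph sketches before, for other purposes \cite{GKP12,DGBDT26,CCMW26}.

\section{Graph Sketch Compression}\label{sec:compress}
Fix a memoryless algorithm with $nB$ cells, and fix its coins. Let
\[ N=\lfloor n/5\rfloor,\qquad k=\lfloor n^{1/10}\rfloor,\qquad M=\lfloor N/k\rfloor. \]
There are $N$ \emph{centers} and $M$ \emph{slots}. Slot $s$ consists of the $k$ \emph{leaves} $(s,1),\dots,(s,k)$. Each center or leaf $u$ is represented by two vertices $u^0,u^1$. To \emph{link} a center $v$ to a leaf $u$ is to insert the edges $\{v^0,u^0\}$ and $\{v^1,u^1\}$. Let $F(v,u)$ be the set of cells that these two insertions probe.

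For each center $v$ and slot $s$, draw an independent uniform \emph{pick} $X_{v,s}\in[k]$. Going through the pairs $(v,s)$ in a fixed order, link $v$ to $(s,X_{v,s})$. Let $Y$ be the resulting memory. We write $X_v$ for the picks of $v$, and use sets as subscripts in the same way.

The first theorem hides a noticeable fraction of the picks so that the memory holds few bits about them.

\begin{theorem}\label{thm:compress}
Let $\tau\ge1$ be an integer such that the average of $|F(v,u)|$ over all centers and leaves is at most $\tau/4$. Put
\[ \rho=(B\tau)^{-\tau}/4,\qquad \Lambda=(\tau N+44n)w. \]
There are sets $D_{v,s}\subseteq[k]$, each either empty or of size at least $\rho k/2$, with the following properties. Call $X_{v,s}$ \emph{hidden} if it lies in $D_{v,s}$, and let $\Gamma$ be the array $X$ with every hidden pick replaced by $*$.
\begin{enumerate}
\item[(a)] At least $N/44$ centers are \emph{rich}, meaning that $\sum_s|D_{v,s}|\ge\rho Mk/2$.
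\item[(b)] $H(Y\mid\Gamma)\le\Lambda$.
\end{enumerate}
\end{theorem}

The plan is to keep each cell with probability $1/B$ and hide the links that probe only kept cells. This can fail for a center whose links all share a cell, so we first grant each center a core of at most $\tau$ cells. Choosing a maximal core is a standard step in sunflower arguments (e.g.\ \cite{ALWZ21}), which were applied to non-adaptive data structures in \cite{NR18}.

\begin{proof}
Let $p=1/B$ and $\theta=p/\tau$. At most a quarter of the sets $F(v,u)$ have more than $\tau$ cells. So for at least $N/2$ centers $v$, at least half of the sets $F(v,u)$ have at most $\tau$ cells. Fix such a $v$, and let $\mathcal F$ be the multiset of these small sets. Let $K_v$ be an inclusion-maximal set of cells that is contained in at least a $\theta^{|K_v|}$ fraction of $\mathcal F$. It exists because the empty set qualifies, and $|K_v|\le\tau$. Let $\mathcal G$ be the multiset of sets $F\setminus K_v$ with $K_v\subseteq F\in\mathcal F$. By maximality, any set $R$ of cells is contained in at most a $\theta^{|R|}$ fraction of $\mathcal G$.

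Let $C_0$ contain each cell independently with probability $p$, and put $U_v=\E_{G\in\mathcal G}\,p^{-|G|}\mathbf 1[G\subseteq C_0]$. Then $\E U_v=1$, and
\[ \E U_v^2=\E_{G,G'\in\mathcal G}p^{-|G\cap G'|}\le\E_{G\in\mathcal G}\sum_{R\subseteq G}(\theta/p)^{|R|}\le(1+1/\tau)^\tau\le e. \]
By the Paley--Zygmund inequality, $U_v\ge1/2$ with probability at least $1/(4e)>1/11$. When this happens, the fraction of leaves $u$ with $F(v,u)\subseteq K_v\cup C_0$ is at least $\frac12\theta^{|K_v|}\cdot\frac12p^{\tau-|K_v|}\ge\rho$.

Let $U$ count the centers with $U_v\ge1/2$. Since $\E U\ge N/22$ and $\E|C_0|=n$, some outcome satisfies $U-N|C_0|/(44n)\ge N/44$. For this outcome $U\ge N/44$, and $|C_0|\le44n$ because $U\le N$. Let $C=C_0\cup\bigcup_vK_v$. Define $D_{v,s}=\{x:F(v,(s,x))\subseteq C\}$ if this set has at least $\rho k/2$ elements, and $D_{v,s}=\emptyset$ otherwise. Discarding the small sets loses at most $\rho Mk/2$ leaves per center, which proves (a).

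A cell outside $C$ is probed only by links whose picks are not hidden. The algorithm is memoryless, so $\Gamma$ determines the content of that cell. The cells of $C$ hold at most $\Lambda$ bits, which proves (b).
\end{proof}

Given $\Gamma$, the picks are still independent, and a hidden pick is uniform on $D_{v,s}$. The memory holds $O(\tau w)$ bits about the hidden picks per center, but these bits may correlate different centers. We now remove most of this correlation.

Let $r\le N/200$ and $L=\lfloor N/(200r)\rfloor$. Independently of $X$, draw a uniform ordering $\pi$ of the centers, a uniform $h\in\{0,r,\dots,(L-1)r\}$, and a uniform set $A$ of slots of some given size. Let $P$ be the first $h$ centers, $Q$ the next $r$, and $J$ the rest. Put $\cZ=(P,\Gamma,X_P,Y)$. For $v\notin P$, let $\nu_v$ be the law of $X_v$ given $\cZ$, and define its \emph{deficiency}
\[ \delta_v=\sum_{s:\,\Gamma_{v,s}=*}\log|D_{v,s}|-H(\nu_v)\ \ge 0. \]
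The \emph{real law} is the law of $(X_Q,X_{J\times A})$ given $(\cZ,\pi,A)$. In the \emph{ideal law}, each $X_v$ with $v\in Q$ is drawn from $\nu_v$, the array $X_{J\times A}$ is drawn from its law given $\Gamma$ alone, and all these draws are independent.

\begin{theorem}\label{thm:decouple}
The average of $\delta_v$ over $v\notin P$ has expectation at most $2\Lambda/N$. Moreover,
\[ \E\KL(\mathrm{real}\,\|\,\mathrm{ideal})\le\frac{2r\Lambda}{NL}+\frac{\Lambda}{\lfloor M/|A|\rfloor}. \]
\end{theorem}

\begin{proof}
For $0\le j<N$ let $d_j=I(X_{\pi(j+1)};Y\mid\Gamma,\pi,X_{\pi(1)},\dots,X_{\pi(j)})$. The $X_v$ are independent given $\Gamma$, so conditioning on one more of them cannot decrease the information that $Y$ has about another. By the symmetry of $\pi$, the sequence $d_j$ is therefore nondecreasing. Its sum is $I(X;Y\mid\Gamma)\le\Lambda$, so $d_j\le2\Lambda/N$ for $j\le N/2$. Given $h$, the expected average deficiency is $d_h$. This proves the first claim.

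By the chain rule, the expected divergence is a sum of two terms. The first is the expected divergence of the real law of $X_Q$ from $\prod_{v\in Q}\nu_v$. Given $h$, it equals
\[ I(X_Q;Y\mid\Gamma,\pi,X_P)-\sum_{i=h+1}^{h+r}I(X_{\pi(i)};Y\mid\Gamma,\pi,X_P)=\sum_{j=h}^{h+r-1}d_j-rd_h\le r(d_{h+r}-d_h). \]
The average over $h$ telescopes to at most $rd_{Lr}/L\le2r\Lambda/(NL)$.

The second term is $I(X_{J\times A};Y\mid\Gamma,\pi,h,A,X_{P\cup Q})$. Draw $\lfloor M/|A|\rfloor$ disjoint random sets of slots, each distributed as $A$. The corresponding subarrays of $X_J$ are conditionally independent, so their conditional mutual informations with $Y$ sum to at most $H(Y\mid\Gamma)\le\Lambda$. Each of these equals the second term.
\end{proof}

\section{Implications for Connectivity}\label{sec:lb}
Figure~\ref{fig} extends the random graph of Section~\ref{sec:compress} to a legal stream of $O(n^2)$ updates. It has an integer parameter $a$, chosen below. It uses $q=k^3$, and $2k+2$ further vertices $g_i^c$ with $0\le i\le k$ and $c\in\{0,1\}$, called \emph{hubs}.

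\begin{figure}[ht]
\begin{enumerate}
\item Draw $X$ and insert its links.
\item Draw $P,Q,J$ as above with $r=kq$. In the order given by $\pi$, name the centers of $Q$ as $v_{i,j}$, for $i\in[k]$ and $j\in[q]$. Draw uniformly random disjoint sets $A_1,\dots,A_k$ of $a$ slots each, and let $A$ be their union. Give each leaf $u$ of these slots a uniform color $\chi(u)\in\{0,1\}$. For each $v=v_{i,j}$ draw a uniform subset $T_v\subseteq A_i$.
\item Call $v\in Q$ \emph{active} if $T_v\neq\emptyset$ and the leaves $(s,X_{v,s})$, $s\in T_v$, all have the same color. Let $b_v$ be that color if $v$ is active, and $0$ otherwise.
\item Delete the link of every pair $(v,s)$, except when $v\in J$ and $s\notin A$, or when $v$ is active and $s\in T_v$.
\item For all $i\in[k]$ and $c\in\{0,1\}$, insert $\{u^c,g_i^{c\oplus\chi(u)}\}$ for each leaf $u$ of $A_i$, and $\{v^c,g_i^c\}$ for each inactive $v$ among $v_{i,1},\dots,v_{i,q}$.
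\item Draw a uniform $j\in[q]$. For all $i\in[k]$ and $c\in\{0,1\}$, insert $\{v_{i,j}^c,g_{i-1}^c\}$.
\item Insert $\{g_0^0,g_k^0\}$. Join $g_0^0$ to every vertex other than the hubs and the vertices representing centers of $Q$ or leaves of $A$.
\end{enumerate}
\caption{The hard stream.}\label{fig}
\end{figure}

After step 5, the hubs lie in distinct components, and for each $v$ among $v_{i,1},\dots,v_{i,q}$ the vertex $v^c$ lies in the component of $g_i^{c\oplus b_v}$. Step 6 arranges these components into two strands, which cross at position $i$ exactly when $b_{v_{i,j}}=1$. Hence
\begin{equation}\label{eq:parity}
\text{the final graph is connected}\iff b_{v_{1,j}}\oplus\dots\oplus b_{v_{k,j}}=1.
\end{equation}

For $v\in Q$, let the \emph{view} $W_v$ consist of the picks of $v$ whose links are deleted, together with a flag saying whether $v$ is active. Fix $\cZ$, a center $v\notin P$ and a set $A'$ of $a$ slots. Draw $X_v\sim\nu_v$, a uniform $T_v\subseteq A'$ and a uniform coloring $\chi$ of the leaves of $A'$. With $b_v$ and $W_v$ defined as above, put
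\[ \beta(v,A')=\E\Bigl|\E\bigl[(-1)^{b_v}\mid W_v,T_v,\chi\bigr]\Bigr|\in[0,1]. \]
This measures how well $b_v$ can be predicted from the view. We first show that small deficiency prevents perfect prediction.

\begin{lemma}\label{lem:bias}
Suppose that $\rho k/2\ge\sqrt k$, that all picks of $v$ in $A'$ are hidden, and that $\delta_v+1\le\frac a4\log k$. Then $\beta(v,A')\le1-\frac12 8^{-a}$.
\end{lemma}

\begin{proof}
Draw the picks of $v$ outside $A'$ according to $\nu_v$. Let $\nu$ be the resulting conditional law on $[k]^{A'}$, and let $x,x'$ be independent samples from $\nu$. The outside picks have entropy at most $\sum\log|D_{v,s}|$, summed over those of them that are hidden. By the chain rule,
\[ \E H(\nu)\ge\sum_{s\in A'}\log|D_{v,s}|-\delta_v\ge\tfrac a4\log k+1. \]
Fano's inequality gives $H(\nu)\le1+(1-\max_y\nu(y))\,a\log k$. Also $\Pr(x\ne x'\mid\nu)\ge1-\max_y\nu(y)$. Therefore $\Pr(x\neq x')\ge1/4$.

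Now fix the outside picks, $\chi$, and a nonempty $T=T_v$. For $y\in[k]^{A'\setminus T}$, let $p_c(y)$ be the probability under $\nu$ that the picks off $T$ equal $y$ and all leaves picked in $T$ have color $c$. This is the probability that the view is ``$y$, active'' and $b_v=c$. Since $|p_0-p_1|=p_0+p_1-2\min(p_0,p_1)$,
\[ 1-\beta(v,A')\ge2\E\sum_y\min(p_0(y),p_1(y))\ge2\E\sum_yp_0(y)p_1(y), \]
where the sums count as $0$ if $T$ is empty. The last sum is the probability that $x$ and $x'$ agree off $T$, that $x$ picks only color $0$ in $T$, and that $x'$ picks only color $1$ in $T$. For fixed $x\neq x'$, the set $T$ is exactly the set of slots where they differ with probability $2^{-a}$. The $2|T|$ leaves involved are then distinct, and have the required colors with probability at least $4^{-a}$. So $1-\beta(v,A')\ge2\cdot\frac14\cdot8^{-a}$.
\end{proof}

\begin{theorem}\label{thm:lb}
Let $B\ge\log n$. Suppose a memoryless algorithm uses $nB$ cells and, on every stream of $O(n^2)$ updates, decides with probability at least $2/3$ whether the final graph is connected. Then $t_u=\Omega(\sqrt{\log n/\log B})$.
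\end{theorem}

\begin{proof}
A single insertion can change the correct answer, so $t_u\ge1/3$. Suppose that $t_u^2\log B\le c_0\log n$ for a small constant $c_0$. Set $\tau=\lceil800t_u\rceil$, let $\rho$ and $\Lambda$ be as in Theorem~\ref{thm:compress}, and set
\[ a=\left\lceil\frac{4(40000\Lambda/N+1)}{\log k}\right\rceil=O(\tau),\qquad \eta=\frac{(\rho/64)^a}{160}. \]
Since $\tau\le\log n\le B$, we have $\log(1/\eta)=O(t_u^2\log B)$. For small enough $c_0$ this gives $\rho\ge\eta\ge n^{-1/100}$, and in particular $\rho k/2\ge\sqrt k$. None of these parameters depends on the coins.

Run the algorithm on the stream of Figure~\ref{fig}. The average of $|F(v,u)|$ has expectation at most $2t_u$. So with probability at least $0.99$ the coins satisfy the hypothesis of Theorem~\ref{thm:compress}. Fix such coins. We show that the algorithm then succeeds with probability at most $0.52+o(1)$. Its overall success probability is thus at most $0.53+o(1)$, a contradiction.

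\paragraph{Passing to the ideal law.}
Let $\omega$ denote all the choices in step 2. With $r=k^4$ and $|A|=ka$, Theorem~\ref{thm:decouple} gives
\[ \Delta:=\E\KL(\mathrm{real}\,\|\,\mathrm{ideal})=O(\tau wk^8/n)+O(\tau wak^2)=o(q). \]
The colors, the sets $T_v$ and the division of $A$ into the $A_i$ are independent of $X$. So conditioning on all of $\omega$ changes neither law.

Fix $(\cZ,\omega)$. The updates after step 1 are determined by $X_{J\times A}$, the views $(W_v)_{v\in Q}$ and $j$. As $\cZ$ contains $Y$, these also determine the algorithm's answer. (Define it arbitrarily on combinations that cannot occur.) Let $Z_j$ indicate that the answer for index $j$ agrees with \eqref{eq:parity}. The success probability is the expectation of $\frac1q\sum_jZ_j$ under the real law.

Under the ideal law, condition further on $X_{J\times A}$ and all the views. All $q$ answers are now fixed and the bits $b_v$ are independent. Hence the $Z_j$ are independent, and $Z_j=1$ with probability at most
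\[ \sigma_j=\frac12+\frac12\prod_{v\in\{v_{1,j},\dots,v_{k,j}\}}\Bigl|\E\nolimits_{\mathrm{ideal}}\bigl[(-1)^{b_v}\mid W_v\bigr]\Bigr|. \]
The $\sigma_j$ depend on disjoint sets of views, so they too are independent under the ideal law. Let $\bar\sigma_j$ be their means. For $\lambda>0$, Hoeffding's lemma gives
\[ \E\nolimits_{\mathrm{ideal}}\,e^{\lambda\sum_jZ_j}\le\prod_j\bigl(1+(e^\lambda-1)\bar\sigma_j\bigr)\le\exp\Bigl(\lambda\sum_j\bar\sigma_j+q\lambda^2/8\Bigr). \]
The Donsker--Varadhan inequality states that $\E_{\mathrm{real}}f\le(\ln2)\KL(\mathrm{real}\,\|\,\mathrm{ideal})+\ln\E_{\mathrm{ideal}}e^f$. Apply it to $f=\lambda\sum_jZ_j$ with $\lambda=1/10$, and average over $(\cZ,\omega)$. The indices $j$ are symmetric, and the colors and sets $T_v$ are independent for different $i$. So the success probability is at most
\begin{equation}\label{eq:success}
\frac12+\frac12\E\prod_{i=1}^k\beta(v_{i,1},A_i)+\frac1{80}+\frac{10\Delta}q.
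\end{equation}

\paragraph{Bounding the product.}
Call $\cZ$ \emph{typical} if the average deficiency outside $P$ is at most $200\Lambda/N$ and every rich center has at least $\rho M/4$ hidden picks. The first condition fails with probability at most $0.01$, by Theorem~\ref{thm:decouple} and Markov's inequality. The second fails with probability at most $Ne^{-\rho M/16}=o(1)$, by a Chernoff bound.

Fix a typical $\cZ$. At most $N/200$ centers lie in $P$, and at most $N/200$ others have $\delta_v>40000\Lambda/N$. This leaves at least $N/44-N/100\ge N/80$ rich centers outside $P$ with $\delta_v+1\le\frac a4\log k$. For each of them, a uniform set of $a$ slots contains only hidden picks with probability at least $(\rho/4-a/M)^a\ge(\rho/8)^a$. By Lemma~\ref{lem:bias}, a uniform center $v\notin P$ and a uniform $a$-set $A'$ satisfy
\[ \E\beta(v,A')\le1-\tfrac1{80}\,(\rho/8)^a\cdot\tfrac12 8^{-a}=1-\eta. \]
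Given $\cZ$, the pairs $(v_{i,1},A_i)$ are distributed as $k$ independent such pairs, conditioned on the centers being distinct and the sets disjoint. That event has probability $1-O(k^2a^2/M)=1-o(1)$. So the product in \eqref{eq:success} has conditional expectation at most $(1-\eta)^k+o(1)=o(1)$. Allowing for atypical $\cZ$, the bound \eqref{eq:success} is at most $\frac12+\frac1{200}+\frac1{80}+o(1)\le0.52+o(1)$.
\end{proof}

\section{Matching Algorithms}\label{sec:ub}
This section does not use the notation of the lower bound. Identify the set $E$ of vertex pairs with a subset of $[n^2]$. We work over $\F_p$ for a prime $p$ that is a sufficiently large polynomial in $n$. As in \cite{AGM12}, each vertex $u$ has a vector $x^u\in\{-1,0,1\}^E$: a present edge $\{u,v\}$ with $u<v$ contributes $+1$ to $x^u$ and $-1$ to $x^v$. For a vertex set $S$, the support of $\sum_{u\in S}x^u$ is the cut of $S$. Every vertex stores the image of its vector under the same linear map, so adding these images gives the sketch of any cut.

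Draw uniform tables $f_1,f_2\in\F_p^n$. The \emph{fingerprint} of $y\in\F_p^E$ is $\sum_{u<v}y_{\{u,v\}}f_1(u)f_2(v)$. By the Schwartz--Zippel lemma, two fixed distinct vectors have the same fingerprint with probability at most $2/p$. A \emph{bucket} for $y$ stores $\sum_ey_e$, $\sum_ey_ee$ and the fingerprint. The first two values determine the only vector with a single nonzero entry that $y$ could equal, and the fingerprint checks it. This \emph{singleton test} errs with probability at most $2/p$ on a fixed $y$.

We first need exact recovery of small cuts. We use an invertible Bloom lookup table \cite{GM11} backed by an algebraic stash, a combination due to Belazzougui, Kucherov and Walzer \cite{BKW24}. Making the number of tables equal to the capacity of the stash produces the square root.

\begin{lemma}\label{lem:sparse}
Let $c$ be a constant, $\log^2n\le b\le n$ and $K=O(\sqrt b)$. There is a random linear map $\Phi$ with $O(b)$ rows and $O(\sqrt{\log n/\log b})$ nonzero entries per column, and a decoder, with the following guarantee. For each fixed $x\in\{-1,0,1\}^E$, with probability at least $1-n^{-c}$, the decoder given $\Phi x$ returns $x$ if $x$ has at most $K$ nonzero entries, and returns ``dense'' otherwise. The map is stored in $O(n)$ words, a column is computed in $O(\sqrt{\log n/\log b})$ time, and decoding takes expected time $b\polylog n$.
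\end{lemma}

\begin{proof}
Let $z=\max\{20,\lceil\sqrt{20(c+1)\log n/\log b}\,\rceil\}$ and $m=\lfloor b/z\rfloor$. As $z=O(b^{1/4})$, we have $4K/m\le b^{-1/5}$. Keep $z$ tables of $m$ buckets, and place coordinate $e$ in bucket $h(e,r)$ of table $r$. Also keep the fingerprint of $x$ and the power sums $\sum_ex_ee^i$ for $0\le i<2z$. These sums determine any vector with at most $z$ nonzero entries, and the Berlekamp--Massey algorithm with root finding recovers it in expected time polynomial in $z$ and $\log n$ \cite{GG13}.

For $h$ we use a standard construction in the style of \cite{Sie04}. Let $h(e,r)=\sum_{i=1}^dT_i[g_i(e,r)]\bmod m$, where the $g_i$ are independent universal hash functions into $[n]$, the $T_i\in\mathbb Z_m^n$ are uniform, and $d$ is a large constant. Consider a fixed set of at most $Kz\le n^{2/3}$ keys. Except with probability $n\cdot n^{-d/3}$, each key reads some table entry that no other key reads. The hash values of these keys are then independent and uniform.

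The decoder repeatedly finds a bucket that passes the singleton test and subtracts its coordinate from the whole sketch. It stops after $K$ steps or when there is no such bucket. It then decodes the remainder from the power sums. It returns the resulting candidate if the candidate has at most $K$ nonzero entries and the fingerprint of $x$. In all other cases it returns ``dense''.

Suppose first that all fingerprint comparisons are replaced by exact comparisons of vectors. Then the answer is right whenever $x$ has more than $K$ nonzero entries. Otherwise it is right unless some $s>z$ coordinates of the support leave no singleton bucket in any table. In one table this requires at least $s/2$ of them to land in an already occupied bucket. For independent hash values this has probability at most $2^s(s/m)^{s/2}\le(4K/m)^{s/2}$. The total is at most
\[ \sum_{s>z}K^s(4K/m)^{sz/2}\le\sum_{s>z}b^{(1-z/10)s}\le\sum_{s>z}b^{-zs/20}\le n^{-c-1}. \]
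This exact run does not depend on $f_1,f_2$ and makes $O(n^2)$ comparisons. So the actual run agrees with it except with probability $O(n^2/p)$. For $d$ and $p$ large enough, the three error terms sum to at most $n^{-c}$.
\end{proof}

\begin{theorem}\label{thm:ub}
Let $c$ be a constant and $\log^2n\le B\le n$. There is a linear sketch that occupies $O(nB)$ words, including its hash functions, has $t_u=O(\sqrt{\log n/\log B})$, and returns a spanning forest with probability at least $1-n^{-c}$. On a word RAM, an update takes expected time $O(\sqrt{\log n/\log B}+\log\log n)$ and a query takes expected time $nB\polylog n$.
\end{theorem}

\begin{proof}
Choose $R=\Theta(\log n)$ with $n(29/32)^R\le n^{-c-1}$. Let $K$ be the least power of two that is at least $R$, and let $\ell=\lceil2\log n\rceil+2$. For each round $i\in[R]$ draw two tables $\xi_i,\xi_i'$ of $n$ uniform $\ell$-bit strings. The \emph{level} of $\{u,v\}$ in round $i$, where $u<v$, is the number of leading zeros of $\xi_i(u)\oplus\xi_i'(v)$. Levels are pairwise independent within a round and independent across rounds. Each vertex $u$ stores:
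\begin{itemize}
\item $\Phi x^u$, where $\Phi$ comes from Lemma~\ref{lem:sparse} with $b=B$ and failure probability $n^{-c-3}$;
\item for each $i\in[R]$ and $\log K\le j\le\ell$, one bucket for the coordinates of $x^u$ that have level $j$ in round $i$.
\end{itemize}
This is $O(B+\log^2n)$ words per vertex. An edge is stored in a given round with probability $1/K$, so in at most one round in expectation. This gives the bound on $t_u$.

To find those rounds quickly, store for each $u$ the first $\log K$ bits of $\xi_1(u),\dots,\xi_R(u)$ packed into $O(\log\log n)$ words, and likewise for $\xi'$. The edge $\{u,v\}$ is stored in round $i$ exactly when the corresponding fields are equal. Word-parallel comparison lists these rounds in $O(\log\log n)$ time, plus $O(1)$ per round listed.

For the query, consider the following ideal process, which starts from singleton components. In round $i$, a component whose cut has between $1$ and $K$ edges selects the first of them. A component with a larger cut takes the largest $j\ge\log K$ such that exactly one cut edge has level $j$ in round $i$, if there is such a $j$, and selects that edge. Components are then merged along the selected edges, and a maximal acyclic subset of these edges, taken in a fixed order, joins the forest.

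The components at the start of round $i$ are independent of the levels in round $i$. Given a cut with $s>K$ edges, choose $j$ with $1/4<s2^{-j}\le1/2$. Then $\log K\le j\le\ell$. By pairwise independence, exactly one cut edge has level at least $j$ with probability at least $s2^{-j}(1-s2^{-j})\ge3/16$. So every component with a nonempty cut selects an edge with probability at least $3/16$. If $t$ components select an edge, the number of components with a nonempty cut falls by at least $t/2$. Its expectation thus shrinks by a factor $29/32$ per round. After $R$ rounds the forest is spanning, except with probability $n^{-c-1}$.

The actual query sums the sketches in each component and runs the decoder of Lemma~\ref{lem:sparse}. If the answer is ``dense'', it applies singleton tests to the buckets of the current round. The ideal process depends only on the graph and the levels, so its at most $nR$ cuts are independent of $\Phi$, $f_1$ and $f_2$. By a union bound, all decodings and tests on these cuts are correct, except with probability $nR(n^{-c-3}+2\ell/p)\le n^{-c-1}$. In that event the actual query follows the ideal process, by induction on the rounds. Each round takes expected time $nB\polylog n$.
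\end{proof}

\subsection{Worst-case and buffered updates}
In Theorem~\ref{thm:ub} a few edges are stored in many rounds. To avoid this we assign each edge to a single round. The rounds are then dependent, so we select edges by a rule that never reveals that a surviving edge belongs to a past round.

\begin{theorem}\label{thm:wc}
Let $c$ be a constant and $\log^6n\le B\le n$. There is a random linear sketch with $O(nB)$ rows, and $O(\sqrt{\log n/\log B})$ nonzero entries in every column, that returns a spanning forest with probability at least $1-n^{-c}$.
\end{theorem}

\begin{proof}
Let $R=\lceil\log n\rceil+1$ and $K=\lceil C\log^2n\rceil$ for a large constant $C$, and let $\ell$ be as before. Give each edge an independent label $(i,j)$. The round $i$ is uniform in $[2R]$. Independently, the level equals $j$ with probability $2^{-j}$ for $1\le j<\ell$, and equals $\ell$ otherwise. Take $\Phi$ from Lemma~\ref{lem:sparse} with $b=B/\log^2n\ge B^{2/3}$ and failure probability $n^{-c-3}$. Vertex $u$ stores $\Phi x^u$ and, for each label, the image under $\Phi$ of the part of $x^u$ with that label. An edge affects four of these images, which gives the stated size and sparsity.

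The ideal process has $R$ rounds and treats cuts with at most $K$ edges as before. In round $i$, a larger cut takes the largest $j$ such that it contains an edge labeled $(i,j)$, if there is one, and selects the first such edge.

Condition on the selections before round $i$, including the labels of the edges selected from large cuts. Selected edges now lie inside components. For every other edge, the conditioning only excludes certain labels from rounds before $i$, separately for each edge. Hence the edges of a current cut still have independent labels. For each of them, the probabilities of all round-$i$ labels are multiplied by a common factor in $[1,2]$.

Fix a current cut with more than $K$ edges, and let $\mu_j$ be the expected number of its edges labeled $(i,j)$. It has no edge of round $i$ with probability at most $e^{-K/(2R)}$. If $\mu_j\le K/6$, then more than $K$ of its edges are labeled $(i,j)$ with probability at most $2^{-K}$. If $\mu_j>K/6$, then $j<\ell$ and $\mu_{j+1}\ge K/12$, so $j$ is its largest occupied level with probability at most $e^{-K/12}$. For large $C$, a union bound shows that with probability $1-n^{-c-1}$ every large cut selects an edge from a label class of size at most $K$. Each round then at least halves the number of components with a nonempty cut, so the final forest is spanning.

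For a dense cut, the actual query decodes the classes $(i,\ell),(i,\ell-1),\dots$ until it finds a nonempty one. The ideal process is independent of $\Phi$. A union bound over its $O(n\log^2n)$ decodings shows that the query follows it, except with probability $n^{-c-1}$.
\end{proof}

Finally, we give up linearity. Batching updates for fast algebraic processing is a known way to speed up sketches \cite{KNPW11,AY20}. It applies here because the only expensive part of Theorem~\ref{thm:ub} is a single sparse recovery sketch.

\begin{theorem}\label{thm:buf}
For every constant $c$ there is a word RAM streaming algorithm that uses $O(n\log^2n)$ words, has amortized expected update time $O((\log\log n)^3)$, and returns a spanning forest with probability at least $1-n^{-c}$.
\end{theorem}

\begin{proof}
In Theorem~\ref{thm:ub}, replace $\Phi x^u$ by the fingerprint of $x^u$ and its first $2K$ power sums. These recover every cut with at most $K$ edges and reject a fixed larger cut with probability at least $1-2/p$. So the correctness proof is unchanged.

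Each vertex buffers $K$ signed updates $(e_j,\Delta_j)$ before adding them to its power sums, and all buffers are flushed at a query. The increments are the first $2K$ coefficients of the power series $\sum_j\Delta_j/(1-e_jy)$. Add the fractions along a balanced binary tree and perform one power series division. With fast polynomial multiplication this takes $O(K\log^2K\log\log K)$ field operations \cite{GG13}. As $K=O(\log n)$, that is $O((\log\log n)^3)$ per update. The rest of an update takes expected time $O(\log\log n)$.
\end{proof}

\begin{thebibliography}{CCMW26}
\small
\bibitem[AGM12]{AGM12} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{SODA}, 2012.
\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 194(3), 2021.
\bibitem[AY20]{AY20} J.~Alman and H.~Yu. Faster update time for turnstile streaming algorithms. In \emph{SODA}, 2020.
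\bibitem[BKW24]{BKW24} D.~Belazzougui, G.~Kucherov, and S.~Walzer. Better space-time-robustness trade-offs for set reconciliation. In \emph{ICALP}, 2024.
\bibitem[BL15]{BL15} J.~Brody and K.~G. Larsen. Adapt or die: Polynomial lower bounds for non-adaptive dynamic data structures. \emph{Theory of Computing}, 11, 2015.
\bibitem[CCMW26]{CCMW26} Z.~Chao, J.~Cen, H.~Ma, and H.~Wang. Space-optimal algorithms for spanning forests in dynamic streams at every confidence level: With and without deletion constraints. arXiv:2611.04365, 2026.
\bibitem[DGB$^+$26]{DGBDT26} Q.~De~Man, G.~Gill, M.~A. Bender, L.~Dhulipala, and D.~Tench. Hybrid sketching methods for dynamic connectivity on sparse graphs. arXiv:2605.15173, 2026.
\bibitem[GG13]{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.
\bibitem[GKP12]{GKP12} A.~Goel, M.~Kapralov, and I.~Post. Single pass sparsification in the streaming model with edge deletions. arXiv:1203.4900, 2012.
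\bibitem[GM11]{GM11} M.~T. Goodrich and M.~Mitzenmacher. Invertible Bloom lookup tables. In \emph{Allerton}, 2011.
\bibitem[KNPW11]{KNPW11} D.~M. Kane, J.~Nelson, E.~Porat, and D.~P. Woodruff. Fast moment estimation in data streams in optimal space. In \emph{STOC}, 2011.
\bibitem[LNN15]{LNN15} K.~G. Larsen, J.~Nelson, and H.~L. Nguy\~{\^{e}}n. Time lower bounds for nonadaptive turnstile streaming algorithms. In \emph{STOC}, 2015.
\bibitem[Mon08]{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Transactions on Telecommunications}, 19(4), 2008.
\bibitem[NR18]{NR18} S.~Natarajan Ramamoorthy and A.~Rao. Lower bounds on non-adaptive data structures maintaining sets of numbers, from sunflowers. In \emph{CCC}, 2018.
\bibitem[NY19]{NY19} J.~Nelson and H.~Yu. Optimal lower bounds for distributed and streaming spanning forest computation. In \emph{SODA}, 2019.
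\bibitem[PTW10]{PTW10} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. In \emph{FOCS}, 2010.
\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.
\bibitem[Sie04]{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM Journal on Computing}, 33(3), 2004.
\bibitem[T$^+$22]{GZ22} D.~Tench et al. GraphZeppelin: Storage-friendly sketching for connected components on dynamic graph streams. In \emph{SIGMOD}, 2022.
\bibitem[T$^+$25]{Land25} D.~Tench et al. Exploring the landscape of distributed graph sketching. In \emph{ALENEX}, 2025. arXiv:2410.07518.
\bibitem[VY11]{VY11} E.~Verbin and W.~Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. In \emph{SODA}, 2011.
\bibitem[Yu21]{Yu21} H.~Yu. Tight distributed sketching lower bound for connectivity. In \emph{SODA}, 2021.
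\end{thebibliography}
\end{document}
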